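\documentclass[a4paper,12pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}
\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\PP{\mathbb{P}}
\def\Aff{\mathbb{A}}
\def\EE{\mathbb{E}}
\def\HH{\mathbb{H}}
\def\cO{\mathcal{O}}
\def\cH{\mathcal{H}}
\def\cL{\mathcal{L}}
\def\cG{\mathcal{G}}
\def\fL{\mathfrak{L}}
\def\fM{\mathfrak{M}}
\def\ii{\mathfrak{i}}
\def\bw{\bar w}
\def\gr{\mathrm{gr}}
\def\ord{\mathrm{ord}}
\def\proof{\noindent{\bf Proof. }}
\def\qed{\hfill$\square$\bigskip}

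\title{A Hertling inequality in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Hertling's bound for the variance of the spectrum of an isolated hypersurface singularity holds for plane curves and fails in four variables. We prove a replacement in any number $n$ of variables. If the gradient satisfies a \L ojasiewicz inequality with weights $w_1,\dots,w_n$, the variance is at most $(n-2\sum w_i)/12$. A dual condition on the Hessian gives the reverse inequality. In both cases equality characterizes the semi-quasi-homogeneous germs. The two bounds come from a comparison of the whole spectrum with a quasi-homogeneous one. To obtain it we read the spectrum as the splitting type of a vector bundle on the projective line in large characteristic.
\end{abstract}

\def\abstractname{Résumé}

\begin{abstract}
La majoration de Hertling pour la variance du spectre est vraie pour les courbes planes et fausse en quatre variables. Nous en démontrons un substitut en toute dimension. Une inégalité de \L ojasiewicz de poids $w_1,\dots,w_n$ pour le gradient majore la variance par $(n-2\sum w_i)/12$, et une condition duale sur la hessienne donne l'inégalité opposée. L'égalité caractérise les germes semi-quasi-homogènes. La preuve interprète le spectre comme le type de scindage d'un fibré sur la droite projective en grande caractéristique.
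\end{abstract}

\tableofcontents

\section{Introduction}

Steenbrink \cite{St} attached a spectrum to every isolated hypersurface singularity, and Varchenko \cite{V} related it to the asymptotics of period integrals. For a germ $f:(\C^n,0)\to(\C,0)$ with Milnor number $\mu$, it consists of rational numbers
$$
0<\alpha_1\le\dots\le\alpha_\mu<n,\qquad \alpha_b+\alpha_{\mu+1-b}=n .
$$
Here $n\ge2$ is the number of variables, and the numbers are those of \cite{B2} shifted by $1$. K. Saito \cite{KS} asked how they are distributed. The simplest measure of their spread is the variance
$$
V=\frac1\mu\sum_{b=1}^{\mu}\Big(\alpha_b-\frac n2\Big)^2 ,
$$
for which Hertling \cite{H} proposed the following bound.

\begin{conjecture}\label{conj}
Every isolated hypersurface singularity satisfies $V\le(\alpha_\mu-\alpha_1)/12$.
\end{conjecture}

Equality holds for quasi-homogeneous germs \cite{H,Di}. M. Saito \cite{S2} proved the inequality for irreducible plane curves, and Brélivet \cite{B1,B2} for all plane curves. Becerra, Katzarkov and Lupercio \cite{BKL1,BKL2} have now disproved it in four variables; see \cite{JKSY} for further examples. This leaves open which general inequality extends the quasi-homogeneous equality.

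For a quasi-homogeneous germ of degree $1$ and weights $w=(w_1,\dots,w_n)$, that equality reads $V=(n-2|w|)/12$, where $|w|=\sum w_i=\alpha_1$. The conjecture keeps $\alpha_1$ and forgets the weights. We keep the weights, and define them for an arbitrary germ. Write $f_i$ and $f_{ij}$ for the partial derivatives of $f$.

\begin{definition}\label{def}
Let $w_1,\dots,w_n$ be rational numbers in $(0,1)$. Put $\bw_i=1-w_i$ and
$$
\|x\|=\max_i|x_i|^{1/w_i},\qquad \rho(x)=\max_i|f_i(x)|^{1/\bw_i}.
$$
We call $w$ a system of {\rm lower weights} of $f$ if $\|x\|=O(\rho)$ near $0$. We call it a system of {\rm upper weights} if $|f_{ij}|=O(\rho^{\,1-w_i-w_j})$ near $0$ for all $i,j$.
\end{definition}

Every germ has weights of both kinds, and the weights of a semi-quasi-homogeneous germ are of both kinds at once. We prove in Theorem \ref{thm:var} that
$$
V\le\frac{n-2|w|}{12}\ \text{ for lower weights},\qquad V\ge\frac{n-2|w|}{12}\ \text{ for upper weights},
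$$
with equality only for semi-quasi-homogeneous germs of weights $w$. In terms of the multiplicity $m$ and the \L ojasiewicz exponent $\theta$ of the gradient this gives, for every isolated singularity,
$$
\frac n{12}\cdot\frac{m-2}{2\theta-m+2}\ \le\ V\ \le\ \frac n{12}\cdot\frac{\theta-1}{\theta+1},
$$
see Corollary \ref{cor:final}. Behind these bounds is Theorem \ref{thm:comp}, which compares the whole spectrum with that of a quasi-homogeneous germ of weights $w$, whether or not such a germ exists.

The comparison uses the convex order. Eriksson and Freixas i Montplet \cite{EF} brought this order into the subject. They proved that a quasi-homogeneous spectrum is dominated by a sum of $n$ uniform variables, and conjectured the same for all germs. Their conjecture is the limit $w\to0$ of one half of Theorem \ref{thm:comp}.

The closest earlier method is that of Liu, Yau and Zhang \cite{LYZ}, who bound the geometric genus by means of the Cartier isomorphism and a count over the cube $\{0,\dots,p-1\}^n$; they credit a related count to Du. The use of the $p$-curvature of a twisted de Rham complex goes back to Ogus and Vologodsky \cite{OV}. Our dimension count is a weighted form of Rosenbrock's comparison between the column degrees and the invariant factors of a polynomial matrix \cite{Ro}. The link between \L ojasiewicz exponents and the size of vanishing cycles comes from Teissier's polar invariants \cite{T}. Its consequence for the single number $\alpha_1$ is known in a finer form \cite{DM}.

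Section \ref{sec:res} expresses the spectrum through Koszul complexes on a resolution.

Section \ref{sec:p} constructs a vector bundle on $\PP^1$ in characteristic $p$ and shows that its splitting type is $p$ times the spectrum, up to a bounded error.

Section \ref{sec:w} turns the two conditions on the weights into estimates in the Brieskorn lattice.

Section \ref{sec:comp} combines these results to prove the comparison theorem.

Section \ref{sec:var} deduces the bounds for the variance and settles the cases of equality.

\section{The spectrum on a resolution}\label{sec:res}

Replacing $f$ by a Taylor polynomial of high order does not change its spectrum, by finite determinacy. It does not affect Definition \ref{def} either, because $\rho$ is bounded below by a power of $|x|$. So we assume that $f$ is a polynomial.

Let $B\subset\Aff^n$ be an affine neighbourhood of $0$ containing no other critical point. Let $\pi:Y\to B$ be a projective embedded resolution which is an isomorphism outside $0$, with reduced exceptional divisor $E=\sum E_i=\pi^{-1}(0)$. The divisor of $f$ on $Y$ is $N+Z$, where $N=\sum N_iE_i$ and $Z$ is the strict transform. The divisor $E+Z$ has simple normal crossings. We abbreviate $\Omega^q=\Omega^q_Y(\log E)$.

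We use two known results. The first is the computation of the Du Bois complex of the pair $(B,0)$, see \cite[Section 7.3]{PS}. Pull-back of forms gives
\begin{equation}\label{eq:DB}
R\pi_*\Omega^q(-E)=\Omega^q_B\quad(q\ge1),\qquad R\pi_*\cO_Y(-E)=\mathfrak m ,
\end{equation}
where $\mathfrak m$ is the ideal of the origin.

For the second, let $\mathcal F$ be the Milnor fibre and put
$$
\Omega^r_{\rm rel}=\Omega_Y^r(\log(E+Z))\Big/\frac{df}f\wedge\Omega_Y^{r-1}(\log(E+Z)).
$$
For $0<\gamma\le1$, let $\cG_\gamma$ be the restriction of $\cO_Y(-\lceil\gamma N\rceil)$ to the union of the $E_i$ with $\gamma N_i\in\Z$.

\begin{theorem}[\cite{St}, see also {\cite[Section 12.1]{PS}}]\label{thm:St}
With $\lambda=e^{-2\pi i\gamma}$,
$$
H^j\big(Y,\Omega^r_{\rm rel}\otimes\cG_\gamma(-Z)\big)\simeq\gr_F^rH^{r+j}(\mathcal F,\C)_\lambda .
$$
For $r+j=n-1$, the dimension of this space is the multiplicity of $\gamma+n-1-r$ in the spectrum.
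\end{theorem}

Steenbrink works on the normalization of a base change $t=s^e$. There $H^*(\mathcal F)$ is computed by the relative logarithmic complex restricted to the reduced preimage of $E$, and the Hodge spectral sequence degenerates. The sheaves above are the eigensheaves of the direct image of that complex on $Y$.

\begin{definition}
For real $\gamma$ put $\gamma_+=\max(\gamma,0)$ and $\cO_\gamma=\cO_Y(-E-\lfloor\gamma_+N\rfloor)$. For $0\le\beta\le n$, let $S_\beta$ be the complex with terms
$$
S^q_\beta=\Omega^q\otimes\cO_{\beta-n+q}\qquad(0\le q\le n)
$$
and differential $df\wedge$.
\end{definition}

These complexes form a finite decreasing chain which starts at $S_0=(\Omega^\bullet(-E),df\wedge)$.

\begin{proposition}\label{prop:S}
The map $\HH^n(Y,S_\beta)\to\HH^n(Y,S_0)$ is injective, and
$$
\dim\HH^n(Y,S_\beta)\le\#\{b:\alpha_b>\beta\}.
$$
\end{proposition}

\proof
Near a point of $E$ we have $f=y^N$ or $f=y^Nz$ in suitable analytic coordinates. So $df$ is a nowhere vanishing section of $\Omega^1(-N)$. Its Koszul complex is therefore an exact complex of vector bundles, and in particular $S_n$ is exact. The same local forms show that $\frac{df}f\wedge$ identifies $\Omega^r_{\rm rel}(-Z)$ with the kernel of $df\wedge$ on $\Omega^{r+1}$.

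Let $0<\beta\le n$ and write $\beta=\gamma+n-1-r$ with $0<\gamma\le1$. For small $\varepsilon>0$, the quotient $Q_\beta=S_{\beta-\varepsilon}/S_\beta$ is zero in degrees $q\le r$. In degree $q>r$ it is $\Omega^q\otimes\cG_\gamma(-(q-r-1)N)$. Thus $Q_\beta$ is a truncation of the Koszul complex tensored with $\cG_\gamma$. It is quasi-isomorphic to $\Omega^r_{\rm rel}\otimes\cG_\gamma(-Z)$ placed in degree $r+1$. By Theorem \ref{thm:St},
$$
\HH^i(Y,Q_\beta)\simeq\gr_F^rH^{i-1}(\mathcal F,\C)_\lambda .
$$
For $i=n$ the dimension is the multiplicity of $\beta$. Filtering $S_\beta/S_n$ by these quotients gives the bound.

The Milnor fibre has cohomology only in degrees $0$ and $n-1$, and $H^0$ corresponds to $r=0$, $\gamma=1$, that is to $\beta=n$. Hence $\HH^{n-1}(Y,S_0/S_\beta)=0$ for $\beta<n$, which gives the injectivity. For $\beta=n$ the source is zero.
\qed

\section{Geometric description of the spectrum modulo $p$}\label{sec:p}

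Fix monomials $e_1,\dots,e_\mu$ which give a basis of the Milnor algebra. Choose a finitely generated ring $R\subset\C$ over which $f$, $B$ and $\pi$ are defined. After inverting an element of $R$ we may assume the following.
\begin{enumerate}
\item[(1)] The divisor $E+Z$ has relative simple normal crossings.
\item[(2)] The algebra $\cO(B)/(f_1,\dots,f_n)$ is free over $R$ with basis $(e_b)$, and the $x_i$ are nilpotent in it.
\item[(3)] Formula \eqref{eq:DB} and Proposition \ref{prop:S} hold on every closed fibre.
\end{enumerate}
The last point follows from generic flatness, since it concerns finitely many complexes of coherent sheaves. The residue fields $k$ of $R$ at maximal ideals are finite, and their characteristics $p$ are unbounded. In this section we work over such a field, with $p$ odd.

Put
$$
\Lambda=\cO(B)/(f_1^p,\dots,f_n^p),\qquad \square=\{0,\dots,p-1\}^n .
$$
The $f_i$ form a regular sequence at $0$, so $\dim\Lambda=\mu p^n$. The derivations $\partial_i$ act on $\Lambda$. Let $\tau$ be a coordinate on $\PP^1$, let $h=1/\tau$, and set
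$$
\nabla_i=\partial_i+\tau f_i,\qquad \xi_i=h\nabla_i=h\partial_i+f_i .
$$
These operators commute. Since $\partial_i^p=0$, Jacobson's formula gives $\nabla_i^p=\tau^pf_i^p$ and $\xi_i^p=f_i^p$, and both vanish on $\Lambda$. On the trivial bundle $\cL=\Lambda\otimes\cO_{\PP^1}$, the pair $(\nabla_i,\xi_i)$ defines a morphism $\cL(-1)\to\cL$.

\begin{definition}
Let $\cH$ be the cokernel of $\cL(-1)^{\oplus n}\to\cL$, and write $[u]$ for the class of $u$ in $\cH$. Define
$$
\Phi:\cL\to\cH^{\square},\qquad u\mapsto\big([x^Iu]\big)_{I\in\square}.
$$
\end{definition}

We have $[g\,\xi_iu]=-h[(\partial_ig)u]$. Hence
\begin{equation}\label{eq:parts}
[x^I\xi^Lu]=
\begin{cases}
(-h)^{|L|}\dfrac{I!}{(I-L)!}\,[x^{I-L}u]&\text{if }L\le I,\\
0&\text{otherwise,}
\end{cases}
\end{equation}
where $L\le I$ is meant coordinate by coordinate. The same formula holds with $\nabla$ in place of $\xi$ and $-1$ in place of $-h$.

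\begin{lemma}\label{lem:H}
\begin{enumerate}
\item[(a)] $\cH$ is a vector bundle of rank $\mu$. Near $h=0$, the $[e_b]$ form a frame of $\cH$ and the $\xi^Le_b$ with $L\in\square$ form a frame of $\cL$.
\item[(b)] $\Phi$ is an isomorphism over $\Aff^1=\{\tau\ne\infty\}$, and $\det\Phi$ vanishes to order $\mu\sum_{L\in\square}|L|$ at $h=0$.
\item[(c)] $\deg\cH=\mu n(p-1)/2$, and $\Lambda\to H^0(\PP^1,\cH)$ is surjective.
\end{enumerate}
\end{lemma}

\proof
Fix a finite value of $\tau$ and lift a basis of the fibre of $\cH$ to elements $u_b$. The $\nabla_i$ commute and have zero $p$-th power, so the $\nabla^Lu_b$ with $L\in\square$ span the fibre of $\cL$. By \eqref{eq:parts}, the matrix of their images under $\Phi$ is block triangular with diagonal blocks $\pm L!\,\mathrm{Id}$, which are invertible. So they are independent, the fibre of $\cH$ has dimension $\mu$, and $\Phi$ is bijective on the fibre.

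At $h=0$ the fibre of $\cH$ is the Milnor algebra, and the $\mu p^n$ elements $f^Le_b$ span $\Lambda$. This proves (a). In the frames of (a) the diagonal blocks of $\Phi$ are $\pm L!\,h^{|L|}\mathrm{Id}$, which proves (b).

Taking degrees in (b) gives $p^n\deg\cH=\mu p^nn(p-1)/2$. Finally the kernel of $\cL\to\cH$ is a quotient of $\cL(-1)^{\oplus n}$, so its $H^1$ vanishes.
\qed

The bundle $\cH$ is globally generated, so
$$
\cH\simeq\cO(j_1)\oplus\dots\oplus\cO(j_\mu),\qquad 0\le j_1\le\dots\le j_\mu .
$$
To identify the $j_b$ we use an iterated form of Deligne's décalage \cite[1.3.4]{De}.

\begin{lemma}\label{lem:dec}
Let $(K,\nabla)$ be a complex of sheaves with a decreasing filtration $F$. Put
$$
G^rK^q=\{u\in F^{r+p(q-n)}K^q:\ \nabla u\in F^{r+p(q+1-n)}K^{q+1}\}.
$$
Then $\gr_G^rK$ is naturally quasi-isomorphic to the complex $(E_p,d_p)$ of the spectral sequence of $F$, taken in filtration degree $r+p(q-n)$ and total degree $q$.
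\end{lemma}

\proof
Let $Z^a_s=\{u\in F^a:\nabla u\in F^{a+s}\}$ and $a=r+p(q-n)$. In degree $q$ the map is the surjection
$$
Z^a_p/Z_p^{a+1}\longrightarrow Z^a_p/(Z_{p-1}^{a+1}+\nabla Z_{p-1}^{a-p+1}).
$$
Let $u+\nabla v$, with $u\in Z^{a+1}_{p-1}$ and $v\in Z_{p-1}^{a-p+1}$, represent a cycle of the kernel. Then $\nabla u\in F^{a+p+1}$, so $u\in Z_p^{a+1}$. The cycle is thus the boundary of $v$, which lies in the kernel in degree $q-1$. Hence the kernel is acyclic.
\qed

\begin{theorem}\label{thm:split}
For every $b$ we have $0<p\alpha_b-j_b\le n\mu/2$.
\end{theorem}

\proof
{\it Step 1.} Consider the complexes
$$
K_B=\Omega_B^\bullet[\tau^{\pm1}],\qquad K_Y=\Omega^\bullet(-E)[\tau^{\pm1}],\qquad K'=\bigoplus_{a\in\Z}\tau^a\,\Omega^\bullet(-E-a_+N)\subset K_Y ,
$$
with differential $\nabla=d+\tau\,df\wedge$. Let $F^a$ be the part of degree at least $a$ in $\tau$, and define $G$ as in Lemma \ref{lem:dec}. We claim that, up to Frobenius twist and the sign of the differentials,
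\begin{equation}\label{eq:gr}
\gr_G^rK_B\simeq(\Omega_B^\bullet,df\wedge),\qquad \gr_G^rK_Y\simeq S_0,\qquad \gr_G^rK'\simeq S_{r/p},
\end{equation}
the last for $0\le r\le np$.

For a divisor $D$ supported on $E$, the inclusion $\Omega^\bullet(-p\lceil D/p\rceil)\subset\Omega^\bullet(-D)$ of de Rham complexes is a quasi-isomorphism \cite[Section 3]{Ha}. So the Cartier operator identifies the $q$-th cohomology sheaf of $\Omega^\bullet(-D)$ with $\Omega^q(-\lceil D/p\rceil)$. For $D=E+a_+N$ this sheaf is $\Omega^q\otimes\cO_{a/p}$. This computes the terms $E_1$.

Multiplication by $\tau f$ preserves each of the three complexes. For a closed form $\eta$ we have
$$
\nabla\Big(\tau^a\sum_{s=0}^{p-1}\frac{(-\tau f)^s}{s!}\,\eta\Big)=-\tau^{a+p}f^{p-1}df\wedge\eta ,
$$
and the Cartier operator sends $f^{p-1}df$ to $df$. Hence $d_s=0$ for $1\le s<p$ and $d_p=-df\wedge$. Lemma \ref{lem:dec} now gives \eqref{eq:gr}, compatibly with pull-back and with the inclusion $K'\subset K_Y$.

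\medskip
{\it Step 2.} Let $H=H^0(\Aff^1,\cH)$, a free $k[\tau]$-module. Since $\tau^pf_i^p=\nabla_i^p$, we have
$$
\HH^n(B,K_B)=\cO(B)[\tau^{\pm1}]\Big/\sum_i\mathrm{im}\,\nabla_i=H[\tau^{-1}].
$$
The Koszul complex $(\Omega_B^\bullet,df\wedge)$ has cohomology only in degree $n$. So the maps $\HH^n(G^{r+1}K_B)\to\HH^n(G^rK_B)$ are injective. As $G$ is exhaustive and $G^rK_B^n=\tau^r\Omega_B^n[\tau]$, we get $\HH^n(G^rK_B)=\tau^rH$.

Replace $\cO_B$ by $\mathfrak m$ in degree $0$ of $K_B$. Since $n\ge2$, this does not change $\HH^n$ of any $G^s/G^{r+1}$. The new complex maps to $\pi_*K_Y$. By \eqref{eq:DB} and Step 1, this map is an isomorphism on the hypercohomology of each $\gr_G^s$. Therefore
\begin{equation}\label{eq:quot}
\HH^n(Y,G^sK_Y/G^{r+1}K_Y)=\tau^sH/\tau^{r+1}H\qquad(s\le r).
\end{equation}

\medskip
{\it Step 3.} Fix $r$ with $0\le r\le np$. Let $P_r=H^0(\PP^1,\cH)\cap\tau^rH$. Then $P_r/P_{r+1}$ is a subspace of $\tau^rH/\tau^{r+1}H$ of dimension $\#\{b:j_b\ge r\}$.

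By Lemma \ref{lem:H}(c), an element of $P_r$ is the class of a function $g\in\cO(B)$. The form $\pi^*(g\,dx)$ is a section of $\omega_Y=\Omega^n(-E)$, hence a cocycle of $G^0K'$. Its class $c_0\in\HH^n(G^0K'/G^{r+1}K')$ maps to $[g]\in\tau^rH/\tau^{r+1}H$ under \eqref{eq:quot}.

Suppose that $c_0$ lifts to $c_s\in\HH^n(G^sK'/G^{r+1}K')$ for some $s<r$. The image of $c_s$ in $\HH^n(\gr^s_GK_Y)=\tau^sH/\tau^{s+1}H$ is zero. By \eqref{eq:gr} and the injectivity in Proposition \ref{prop:S}, its image in $\HH^n(\gr_G^sK')$ is zero as well. So $c_s$ lifts one step further. By induction, $[g]$ lies in the image of $\HH^n(\gr_G^rK')=\HH^n(Y,S_{r/p})$. Proposition \ref{prop:S} gives
$$
\#\{b:j_b\ge r\}\le\#\{b:\alpha_b>r/p\}.
$$
Taking $r=np$ and then $r=j_b$, we obtain $j_b<p\alpha_b$ for all $b$. Finally, by the symmetry of the spectrum and Lemma \ref{lem:H}(c),
$$
\sum_b(p\alpha_b-j_b)=\frac{p\mu n}2-\frac{\mu n(p-1)}2=\frac{\mu n}2 .
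$$
All terms of this sum are positive, so each is at most $\mu n/2$.
\qed

\section{The weights and the Brieskorn lattice}\label{sec:w}

We return to characteristic zero and let $\xi_i=h\partial_i+f_i$ act on $\C[[x,h]]$. The ring $\C[[x]]$ is free over $\C[[f_1,\dots,f_n]]$ with basis $(e_b)$, and $\xi^Le_b\equiv f^Le_b$ modulo $h$. So every $u\in\C[[x,h]]$ has a unique expansion
\begin{equation}\label{eq:exp}
u=\sum_{a\in\N}\ \sum_{L\in\N^n}\ \sum_{b=1}^\mu c_{a,L,b}\,h^a\xi^Le_b .
\end{equation}
The same successive approximation works over $R$, by condition (2) of Section \ref{sec:p}. Thus {\it if $u$ has coefficients in $R$, then all the $c_{a,L,b}$ lie in $R$}. This is what will make our estimates uniform in $p$.

The quotient $\C[[x,h]]/\sum\mathrm{im}\,\xi_i$ is the formal Brieskorn lattice. It is free over $\C[[h]]$ with basis $([e_b])$. Put
$$
\ord[u]=\min\{a:c_{a,0,b}\ne0\text{ for some }b\},\qquad \nu(u)=\min\{a+\bw\cdot L:c_{a,L,b}\ne0\text{ for some }b\}.
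$$
Then $\nu\ge0$, $\nu(hu)=\nu(u)+1$ and $\nu(\xi_iu)=\nu(u)+\bw_i$. We fix an integer $\kappa>0$ such that all $\kappa w_i$, $\kappa/w_i$ and $\kappa/\bw_i$ are integers.

\begin{proposition}\label{prop:low}
If $w$ is a system of lower weights, there is an integer $C\ge0$ such that $\ord[x^Ie_b]\ge w\cdot I-C$ for all $I\in\N^n$ and all $b$.
\end{proposition}

\proof
Let $\sigma(x)=\sum_i|x_i|^{2\kappa/w_i}$. This is a real polynomial comparable to $\|x\|^{2\kappa}$. Let $\Sigma$ be the set of points $x\ne0$ at which $\sigma$ is critical on the fibre of $f$. At such a point $df=\lambda\,\partial\sigma$ for some $\lambda\in\C^*$.

We claim that $\|x\|=O(|f|)$ on $\Sigma$ near $0$. Otherwise the curve selection lemma gives a real analytic arc $x(s)$ with $x(0)=0$, lying in $\Sigma$ for $s>0$, along which $|f|=o(\|x\|)$. On this arc
$$
s\,\frac{d}{ds}f(x(s))=\lambda\sum_{x_i\not\equiv0}\frac\kappa{w_i}\,|x_i|^{2\kappa/w_i}\,\frac{s\,x_i'}{x_i}.
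$$
Each $sx_i'/x_i$ tends to a positive integer, so the terms do not cancel. Hence $|f|$ is comparable to $|\lambda|\,\|x\|^{2\kappa}$, and
$$
|f_i|=O\big(|\lambda|\,\|x\|^{2\kappa-w_i}\big)=O\big(|f|\,\|x\|^{-w_i}\big)=o\big(\|x\|^{\bw_i}\big).
$$
This gives $\rho=o(\|x\|)$, contrary to the hypothesis.

The Milnor fibre can be taken as $\{f=t,\ \sigma\le\varepsilon\}$ with $0<t\ll\varepsilon\ll1$ \cite[Chapter 2]{Lo}. By the claim there is $C_1$ such that $\sigma$ has no critical value in $[C_1t^{2\kappa},\varepsilon]$ on it. So it retracts by deformation onto
$$
\mathcal F_t=\{f=t,\ \sigma\le C_1t^{2\kappa}\}.
$$
For small real $t>0$ the $\mathcal F_t$ form a semialgebraically trivial family \cite[9.3.2]{BCR}. Every horizontal family of vanishing classes is therefore represented by a semialgebraic family of cycles $\delta_t\subset\mathcal F_t$. The volumes of these cycles are bounded \cite[Chapter 5]{YC}. On $\delta_t$ we have $x^I=O(t^{w\cdot I})$. We also have $|\nabla f|\ge ct$ for some $c>0$, since $f$ is integral over its Jacobian ideal. Hence
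$$
\int_{\delta_t}\frac{x^Ie_b\,dx}{df}=O(t^{w\cdot I-1}).
$$

The Brieskorn lattice $H''=\Omega^n_{\C^n,0}/df\wedge d\Omega^{n-2}_{\C^n,0}$ is a lattice in the Gauss--Manin connection, which is regular singular \cite{SS}. So there is $C_0\ge0$ such that $H''$ contains every section whose periods are all $O(t^{C_0})$. Consequently, for $a\in\N$, a form whose periods are all $O(t^{a+C_0})$ lies in $\partial_t^{-a}H''$. The map $g\,dx\mapsto[g]$ is well defined on $H''$ and sends $\partial_t^{-1}$ to $-h$, because $\partial_t^{-1}(d\eta)=df\wedge\eta$. The proposition follows, with any integer $C\ge C_0+2$.
\qed

For $c\in\frac1\kappa\Z$ put $\ii_c=\{g\in\C\{x\}:|g|=O(\rho^c)\}$. Then $\ii_c=\C\{x\}$ for $c\le0$, and $f_i\,\ii_c\subset\ii_{c+\bw_i}$.

\begin{lemma}\label{lem:der}
If $w$ is a system of upper weights, then $\partial_i\,\ii_c\subset\ii_{c-w_i}$.
\end{lemma}

\proof
Let $x\ne0$ be near $0$ and let $s=\rho(x)$. Consider the polydisc with centre $x$ and radii $\delta s^{w_i}$. Move from $x$ along a segment in this polydisc. As long as $s/2\le\rho\le2s$, the function $f_j$ varies by at most a constant times
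$$
\sum_is^{1-w_i-w_j}\,\delta s^{w_i}=n\,\delta s^{\bw_j}.
$$
For $\delta$ small and independent of $x$, the function $\rho$ can therefore reach neither $s/2$ nor $2s$. So $\rho$ is comparable to $s$ on the whole polydisc, and Cauchy's inequality applies.
\qed

\begin{lemma}\label{lem:sk}
There is an integer $C\ge0$ such that $\ii_c=\sum_if_i\,\ii_{c-\bw_i}$ for all $c>C$.
\end{lemma}

\proof
The ring $\C\{x\}$ is free with basis $(e_b)$ over $A=\C\{y\}$, where $y_i=f_i$. Let $A_c$ be the ideal generated by the $y^L$ with $\bw\cdot L\ge c$. Let $(e_b^*)$ be the dual basis for the trace form, and choose $0\ne\Delta\in A$ with all $\Delta e_b^*\in\C\{x\}$.

Let $g=\sum a_be_b\in\ii_c$. The function $\Delta a_b=\mathrm{Tr}(g\Delta e_b^*)$ is a sum of values over a fibre of the gradient map, on which $\rho=\max|y_i|^{1/\bw_i}$. By Cauchy's inequalities it lies in $A_c$. Hence $a_b\in A_{c-C_1}$, where $C_1$ is the weighted order of $\Delta$.

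So $\bigoplus_{c\ge0}\ii_c$ is a graded submodule of the finitely generated module $\bigoplus_{c\ge0}A_{c-C_1}\C\{x\}$ over the noetherian ring $\bigoplus_{c\ge0}A_c$. It is therefore generated in degrees at most some $C$. Since $A_c=\sum_iy_iA_{c-\bw_i}$ for $c>0$, the lemma follows.
\qed

\begin{proposition}\label{prop:up}
If $w$ is a system of upper weights, there is an integer $C\ge0$ such that $\nu(f^Le_b)\ge\bw\cdot L-C$ for all $L\in\N^n$ and all $b$.
\end{proposition}

\proof
Take $C$ from Lemma \ref{lem:sk}. We show by induction on $c$ that $\nu(g)\ge c-C$ for $g\in\ii_c$. This is clear for $c\le C$. For $c>C$ write
$$
g=\sum_if_ig_i=\sum_i\xi_ig_i-h\sum_i\partial_ig_i,\qquad g_i\in\ii_{c-\bw_i}.
$$
By Lemma \ref{lem:der}, $\partial_ig_i\in\ii_{c-1}$. The induction hypothesis gives $\nu\ge c-C$ for every term. It remains to note that $f^Le_b\in\ii_{\bw\cdot L}$.
\qed

\section{Comparison with a quasi-homogeneous spectrum}\label{sec:comp}

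We work again over a residue field $k$ of $R$. The completed stalk of $\cL$ at $h=0$ is $\Lambda[[h]]$. Let $\widehat H=\bigoplus_bk[[h]][e_b]$ be that of $\cH$, and recall that $H=H^0(\Aff^1,\cH)$. For real $a$ define lattices in $\Lambda((h))$ and in $\widehat H[h^{-1}]^\square$ by
$$
\fL_a=\bigoplus_{L\in\square,\ b}h^{\lceil a-\bw\cdot L\rceil}k[[h]]\,\xi^Le_b,\qquad \fM_a=\bigoplus_{I\in\square}h^{\lceil a+w\cdot I\rceil}\widehat H .
$$
We compare three numbers:
\begin{align*}
\ell(a)&=\dim\big(\Lambda[\tau]\cap\fL_a\big),\\
s(a)&=\dim\big(H^\square\cap\fM_a\big)=\sum_{I\in\square}\sum_{b=1}^\mu\big(j_b+1-\lceil a+w\cdot I\rceil\big)_+,\\
z(a)&=\mu\sum_{L\in\square}\big(1-\lceil a-\bw\cdot L\rceil\big)_+ .
\end{align*}
We will use the identity
\begin{equation}\label{eq:ceil}
\lceil a-\bw\cdot L\rceil+|L|=\lceil a+w\cdot L\rceil .
\end{equation}

\begin{lemma}\label{lem:always}
For any $w$ we have $\ell(a)\le z(a)$ and $\ell(a)\le s(a)$.
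\end{lemma}

\proof
We have $\Lambda[\tau]\cap h\Lambda[[h]]=0$. So $\Lambda[\tau]\cap\fL_a$ injects into $\fL_a/(\fL_a\cap h\Lambda[[h]])$. This space has dimension $z(a)$ by Lemma \ref{lem:H}(a).

For the second inequality, choose a total order on $\square$ refining the partial order. Write a nonzero $u\in\Lambda[\tau]\cap\fL_a$ as $\sum_L\xi^Lu_L$ with $u_L\in\bigoplus_bk((h))e_b$, and let $I$ be the first index with $u_I\ne0$. By \eqref{eq:parts}, the first nonzero component of $\Phi(u)$ is $[x^Iu]=\pm I!\,h^{|I|}[u_I]$. By \eqref{eq:ceil} it lies in $H\cap h^{\lceil a+w\cdot I\rceil}\widehat H$. Filter $\Lambda[\tau]\cap\fL_a$ according to the first index. The $I$-th graded piece then injects into the $I$-th summand of $H^\square\cap\fM_a$.
\qed

\begin{lemma}\label{lem:rev}
Let $C$ be as in Proposition \ref{prop:low} or \ref{prop:up}. It does not depend on $p$.
\begin{enumerate}
\item[(a)] For lower weights, $s(a)\le\ell(a+C)+C\mu p^n$.
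\item[(b)] For upper weights, $z(a+C)\le\ell(a)$.
\end{enumerate}
\end{lemma}

\proof
The expansions \eqref{eq:exp} of $x^Ie_b$ and $f^Le_b$ have coefficients in $R$. So they reduce to expansions in $\Lambda[[h]]$, where $\xi^L=0$ for $L\notin\square$. A coefficient which is zero in $\C$ is zero in $k$. Hence the estimates of Propositions \ref{prop:low} and \ref{prop:up} hold over $k$ with the same $C$.

(a) Take a generator $h^t\xi^Le_b$ of $\fL_{a+C}$. By \eqref{eq:parts} and Proposition \ref{prop:low}, the $I$-th component of its image under $\Phi$ is zero or has order at least
$$
(a+C-\bw\cdot L)+|L|+\big(w\cdot(I-L)-C\big)=a+w\cdot I .
$$
So $\Phi(\fL_{a+C})\subset\fM_a$. By Lemma \ref{lem:H}(b) and \eqref{eq:ceil}, the quotient has dimension
$$
\mu\sum_{L\in\square}\Big(\lceil a+C-\bw\cdot L\rceil+|L|-\lceil a+w\cdot L\rceil\Big)=C\mu p^n .
$$
Since $\Phi:\Lambda[\tau]\to H^\square$ is bijective, the kernel of $H^\square\cap\fM_a\to\fM_a/\Phi(\fL_{a+C})$ is $\Phi(\Lambda[\tau]\cap\fL_{a+C})$. This proves (a).

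(b) Consider the elements $\tau^tf^Le_b$ with $L\in\square$ and $0\le t\le\bw\cdot L-a-C$. They are linearly independent in $\Lambda[\tau]$, they lie in $\fL_a$ by Proposition \ref{prop:up}, and there are $z(a+C)$ of them.
\qed

For bounded random variables, write $P\preceq Q$ if $\EE\,\varphi(P)\le\EE\,\varphi(Q)$ for every convex function $\varphi$. It is equivalent to ask that $\EE P=\EE Q$ and that $\EE(P-\beta)_+\le\EE(Q-\beta)_+$ for all real $\beta$.

Let $X=\alpha_b$ with $b$ uniform in $\{1,\dots,\mu\}$. Let $U_1,\dots,U_n$ be uniform on $[0,1]$, all these variables being independent.

\begin{theorem}\label{thm:comp}
Let $f:(\C^n,0)\to(\C,0)$ have an isolated critical point.
\begin{enumerate}
\item[(a)] If $w$ is a system of lower weights, then
$$
X-\sum_iw_iU_i\ \preceq\ \sum_i(1-w_i)U_i .
$$
\item[(b)] If $w$ is a system of upper weights, then
$$
X-\sum_iw_iU_i\ \succeq\ \sum_i(1-w_i)U_i .
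$$
\end{enumerate}
\end{theorem}

\proof
Both sides have mean $(n-|w|)/2$. Fix $\beta$, put $a=p\beta$, and let $p$ tend to infinity through residue characteristics of $R$. By Theorem \ref{thm:split}, $j_b/p\to\alpha_b$. The sums defining $s$ and $z$ are then Riemann sums over the unit cube, and
$$
\frac{s(a)}{\mu p^{n+1}}\to\EE\Big(X-\sum w_iU_i-\beta\Big)_+,\qquad
\frac{z(a+C)}{\mu p^{n+1}}\to\EE\Big(\sum\bw_iU_i-\beta\Big)_+ .
$$
By Lemmas \ref{lem:always} and \ref{lem:rev}, $s(a)\le z(a+C)+C\mu p^n$ in case (a), and $z(a+C)\le s(a)$ in case (b). Passing to the limit proves the theorem.
\qed

\begin{remark}\rm
Equality of the two laws is equivalent to the quasi-homogeneous formula
$$
\frac1\mu\sum_bt^{\alpha_b}=\prod_i\frac{w_i}{1-w_i}\cdot\frac{t^{w_i}-t}{1-t^{w_i}} .
$$
Taking $\varphi(x)=t^x$ in the theorem turns this formula into an inequality for all $t>0$, $t\neq1$. The left side is at most the right side for lower weights, and at least the right side for upper weights.
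\end{remark}

\section{The variance of the spectrum, Hertling's inequality}\label{sec:var}

We say that $f$ is {\it semi-quasi-homogeneous of weights $w$} if it has $w$-order $1$ and its part of degree $1$ has an isolated critical point. This is equivalent to $\rho$ being comparable to $\|x\|$ near $0$. Indeed, $\rho=O(\|x\|)$ means that each $f_i$ has $w$-order at least $\bw_i$. Given this, $\|x\|=O(\rho)$ means that their parts of degree $\bw_i$ have no common zero other than $0$.

\begin{theorem}\label{thm:var}
Let $f:(\C^n,0)\to(\C,0)$ have an isolated critical point. Then
$$
V\le\frac{n-2|w|}{12}\ \text{ for lower weights},\qquad V\ge\frac{n-2|w|}{12}\ \text{ for upper weights}.
$$
In each case, equality holds if and only if $f$ is semi-quasi-homogeneous of weights $w$.
\end{theorem}

\proof
Let $P=X-\sum w_iU_i$ and $Q=\sum\bw_iU_i$. Their variances are $V+\frac1{12}\sum w_i^2$ and $\frac1{12}\sum\bw_i^2$. Since $\bw_i^2-w_i^2=1-2w_i$, the inequalities follow from Theorem \ref{thm:comp}. If $f$ is semi-quasi-homogeneous of weights $w$, these weights are both lower and upper, so equality holds.

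Conversely, assume equality. The continuous function $\EE(Q-\beta)_+-\EE(P-\beta)_+$ has constant sign, and its integral is half the difference of the variances. So it vanishes, and $P$ and $Q$ have the same law. Comparing the left ends of their supports gives $\alpha_1=|w|$. The number $\alpha_1$ has multiplicity one (\cite{S1}, see also \cite[4.11]{DS}). For small $\varepsilon>0$, the probabilities of $P\le\varepsilon$ and of $Q\le\varepsilon$ are therefore
$$
\frac1\mu\cdot\frac{\varepsilon^n}{n!\prod w_i}\qquad\text{and}\qquad\frac{\varepsilon^n}{n!\prod\bw_i}.
$$
Hence $\mu=\prod\bw_i/w_i$.

Consider the ideals $\mathfrak a=(x_i^{\kappa/w_i})_i$ and $\mathfrak b=(f_i^{\kappa/\bw_i})_i$. Their multiplicities are $\kappa^n/\prod w_i$ and $\mu\kappa^n/\prod\bw_i$, so they are equal. For lower weights, $\mathfrak a$ lies in the integral closure of $\mathfrak b$, by the analytic criterion of integral dependence \cite{LT}. For upper weights, Lemma \ref{lem:der} gives $\partial^Lf_i\in\ii_{\bw_i-w\cdot L}$, so this derivative vanishes at $0$ when $w\cdot L<\bw_i$. Thus $\rho=O(\|x\|)$, and $\mathfrak b$ lies in the integral closure of $\mathfrak a$.

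In both cases Rees's theorem \cite{Re} shows that the two ideals have the same integral closure. So $\rho$ is comparable to $\|x\|$.
\qed

\begin{remark}\rm
For lower weights, comparing supports in Theorem \ref{thm:comp} gives $\alpha_1\ge|w|$. Since $\alpha_\mu-\alpha_1=n-2\alpha_1$, the upper bound can be written
$$
V-\frac{\alpha_\mu-\alpha_1}{12}\ \le\ \frac{\alpha_1-|w|}{6}.
$$
So it limits the failure of Conjecture \ref{conj}. It does not prove that conjecture for new germs, and in particular does not decide the case of three variables. One system of weights must serve along all polar branches at once, so $|w|$ may be much smaller than $\alpha_1$.
\end{remark}

\begin{question}
Can $|w|$ be replaced by an average of local weights over the branches of a polar curve? Is the excess $V-(\alpha_\mu-\alpha_1)/12$ bounded by a constant multiple of $\alpha_1^2$?
\end{question}

We end with the forms of the results which involve no choice of coordinates. Let $m\ge2$ be the multiplicity of $f$. Let $\theta$ be the least number such that $|x|^\theta=O(|\nabla f|)$ near $0$. It exists and is rational \cite{LT}, and $\theta\ge m-1$. Then
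$$
w_1=\dots=w_n=\frac1{\theta+1}
$$
is a system of lower weights, since $\rho^{w_i}$ is comparable to $|\nabla f|^{1/\theta}$.

\begin{corollary}
Every isolated hypersurface singularity satisfies
$$
X-\frac n2\ \preceq\ \frac{\theta}{\theta+1}\sum_{i=1}^n\Big(U_i-\frac12\Big).
$$
In particular $X\preceq U_1+\dots+U_n$, as conjectured in {\rm\cite{EF}}.
\end{corollary}

\proof
Centre both sides of Theorem \ref{thm:comp}(a) for these weights. By Jensen's inequality, removing an independent centred summand, or contracting a centred variable, decreases it in the convex order.
\qed

\begin{corollary}\label{cor:final}
Every isolated hypersurface singularity in $n$ variables satisfies
$$
\frac n{12}\cdot\frac{m-2}{2\theta-m+2}\ \le\ V\ \le\ \frac n{12}\cdot\frac{\theta-1}{\theta+1}.
$$
Each inequality is an equality if and only if the projectivized tangent cone is smooth as a scheme.
\end{corollary}

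\proof
The upper bound is Theorem \ref{thm:var} for the weights $1/(\theta+1)$.

For the lower bound put $\eta=(m-2)/\theta\in[0,1)$. Then $|f_{ij}|=O(|x|^{m-2})=O(|\nabla f|^\eta)$. The number $w_0=(1-\eta)/(2-\eta)$ satisfies $(1-2w_0)/(1-w_0)=\eta$. So $(w_0,\dots,w_0)$ is a system of upper weights, and $1-2w_0=(m-2)/(2\theta-m+2)$.

If either bound is attained, $f$ is semi-quasi-homogeneous with equal weights, which means that its projectivized tangent cone is smooth. Conversely, in that case $\theta=m-1$ and the two bounds coincide.
\qed

\end{document}
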